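# Classifying stratified spaces by their exit paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the stratified homotopy hypothesis, the ∞-category of exit paths determines the stratified homotopy type of a space. We determine what has to be added to recover the space itself, up to a Euclidean factor. For Siebenmann's CS sets, exit paths together with the tangent classifier form a complete invariant up to homeomorphism after multiplication with some $\mathbb R^N$. The same holds for conically smooth spaces and their isomorphisms. There are no assumptions on compactness, fundamental groups or low-dimensional strata. More precisely, we identify the stabilized ∞-category of stratified spaces and open embeddings with an ∞-category of layered ∞-categories fibred over the category of cones, and we describe stable automorphism groups in these terms. This characterizes the finite ∞-categories that occur as exit path categories, correcting a conjecture of Ayala, Francis and Rozenblyum. We also prove the conically smooth approximation conjecture of Ayala, Francis and Tanaka.

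## 1 Introduction

Homotopy theory forgets most of the geometry of a manifold. A classical principle says how little is needed to get it back:

> Up to multiplication with a Euclidean space, a manifold is the same thing as an ∞-groupoid equipped with a stable tangent bundle.

At its core lies the following result of Mazur, whose topological version is due to Hirsch.

**Theorem M** ([Maz61], [Hir66]). *Let $M$ and $M'$ be closed smooth (topological) manifolds of the same dimension. Then $M\times\mathbb R^N\cong M'\times\mathbb R^N$ for large $N$ if and only if there is a homotopy equivalence $M\to M'$ that preserves the stable tangent (micro)bundle.*

A precise version of the principle has three parts.

1. By smooth approximation and the homotopy hypothesis, spaces of smooth maps are spaces of functors between ∞-groupoids of paths.
2. By Theorem M, the ∞-groupoid and the stable tangent bundle determine the manifold stably.
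3. Every finite complex with a stable bundle is realized by a manifold [Wal66]. Tanaka [Tan23] promoted this to an equivalence between thickened compact smooth manifolds and finite spaces over $BO$.

For a stratified space $X$, the ∞-groupoid of paths is replaced by the ∞-category of exit paths $\mathrm{Exit}(X)$ of MacPherson, Treumann and Lurie [HA]. It is *layered*: all of its endomorphisms are invertible. The following conjectures were proposed as analogues of the first and third parts.

**Conjecture 1.0.1** ([AFT17, Conj. 1.5.1]). For conically smooth stratified spaces $X$ and $Y$, the space of conically smooth maps $X\to Y$ is weakly equivalent to the space of continuous stratified maps, via the inclusion.

**Conjecture 1.0.2** ([AFR19, Introduction]). The essential image of $\mathrm{Exit}$ on conically smooth stratified spaces consists of the finite layered ∞-categories.

Three lines of earlier work are relevant.

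1. Building on [Dou21] and [Hai23], Waas [Waa24] proved that $\mathrm{Exit}$ is part of a Quillen equivalence between poset-stratified spaces and layered ∞-categories. The spaces produced there are cell complexes, whose strata need not be manifolds. They are determined only up to stratified homotopy equivalence.
2. Ayala, Francis and Rozenblyum [AFR19] asserted that $\mathrm{Exit}$ is fully faithful on conically smooth spaces. Waas pointed out that their argument uses stratified simplices, which are not conically smooth in the sense of [AFT17]. He also showed that, granting tubular neighborhoods, the assertion is equivalent to Conjecture 1.0.1. Volpe [Vol24] determined when the exit path category of a given conically smooth space is finite.
3. Stratified surgery [BQ75], [Wei94] gives unstable classification results for compact spaces, under dimension hypotheses on the strata. It concerns either spaces with rigidified normal data or Quinn's homotopically stratified spaces. In particular, it does not work within the class of CS sets, which is the usual setting of intersection homology.

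**Question 1.0.3.** This leaves the following questions.

- Q(1) What has to be added to $\mathrm{Exit}(X)$ in order to recover $X$, up to a Euclidean factor?
- Q(2) Can the homotopy type of the stable automorphism group of $X$ be recovered as well?
- Q(3) Which ∞-categories are exit path categories of geometric stratified spaces?
- Q(4) Does Conjecture 1.0.1 hold, and is $\mathrm{Exit}$ fully faithful on the category of [AFT17]?

### 1.1 Content of this article

We treat finite-dimensional CS sets [Sie72] and finite-dimensional conically smooth spaces [AFT17] in parallel. The former include topological pseudomanifolds, and the latter include Whitney stratified spaces [NV23].

In either setting, let $\mathcal Bsc$ be the ∞-category of *basics* $\mathbb R^i\times cL$ and their open embeddings, and write $\sigma=-\times\mathbb R$. Recording the local model at each point of $X$ gives a right fibration
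$$\tau_X\colon \mathrm{Exit}(X)^{\mathrm{op}}\to\mathcal Bsc,$$
called the *tangent classifier*. It was introduced in the smooth setting in [AFT17]. For a manifold, it classifies the tangent bundle.

Our argument has three steps.

1. In Section 3.1, we show that open embeddings which are isotopic on an overlap can be glued after adding one Euclidean coordinate. The new coordinate serves as the time of the isotopy.
2. In Section 3.2, we use one further coordinate to replace embeddings by isomorphisms, also in families.
3. In Section 4, we construct $\tau_X$ in both settings and decompose any stratified space, in finitely many steps, into disjoint unions of basics.

None of these steps uses transversality, handles, tubular neighborhoods or the isotopy extension theorem. This is why CS sets can be included, and why no dimension restrictions appear. We obtain the following answer to Q(1) and Q(2).

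**Theorem A** (Theorem 5.2.1). *Let $X$ and $Y$ be both CS sets or both conically smooth. Passing to exit paths induces a weak equivalence*
$$\operatorname*{colim}_N\ \mathrm{Iso}(X\times\mathbb R^N,Y\times\mathbb R^N)\ \xrightarrow{\ \simeq\ }\ \operatorname*{colim}_N\ \mathrm{Eq}_{/\mathcal Bsc}(\sigma^N\tau_X,\sigma^N\tau_Y),$$
*where $\mathrm{Eq}_{/\mathcal Bsc}$ denotes the space of equivalences over $\mathcal Bsc$.*

*In particular, $X\times\mathbb R^N\cong Y\times\mathbb R^N$ for some $N$ if and only if there is an equivalence $\mathrm{Exit}(X)\simeq\mathrm{Exit}(Y)$ that identifies $\sigma^k\tau_X$ with $\sigma^k\tau_Y$ for some $k$. One may choose $N$ depending only on $k$ and the dimension.*

The tangent classifier cannot be replaced by the tangent bundles of the strata (Example 5.2.4). Conjecture 1.0.2 fails for elementary reasons (Example 5.2.5). The next result gives the correct statement and answers Q(3) for finite ∞-categories.

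**Theorem B** (Theorem 5.1.2 and Corollary 5.2.3). *After stabilization along $\sigma$, the tangent classifier is an equivalence from the ∞-category of stratified spaces and open embeddings to the ∞-category of finite-dimensional right fibrations over $\mathcal Bsc$.*

*In particular, a finite ∞-category $\mathcal C$ is the exit path category of a CS set (of a conically smooth space) if and only if $\mathcal C^{\mathrm{op}}$ admits a right fibration to the topological (smooth) version of $\mathcal Bsc$.*

The closest earlier result is Tanaka's theorem, which treats compact smooth manifolds. Finally, the same local-to-global argument answers Q(4).

**Theorem C** (Theorem 6.0.2). *Conjecture 1.0.1 holds. Furthermore, $\mathrm{Exit}$ is fully faithful on conically smooth spaces, stratified by the components of their strata.*

The second statement is the one asserted in [AFR19]. Our proof does not depend on that paper.

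Theorems A and B are stable results, and they take the local models as input. We do not compute $\mathcal Bsc$, which contains the classification of links.

## 2 Preliminaries

In this section, we fix notation and state the results that we take from the literature. Limits and colimits of spaces are meant in the ∞-categorical sense. A functor is called a right fibration if it induces equivalences on all overcategories.

### 2.1 Two categories of stratified spaces

**Notation 2.1.1.** All spaces are second countable, locally compact, Hausdorff and finite-dimensional. We write $cL$ for the open cone on $L$, with points $[r,z]$ for $r\ge0$ and $z\in L$. The cone $c\emptyset$ is a point. The term *stratified space* refers to one of the following two settings.

1. *Topological.* A space is a CS set. That is, it is filtered by closed subsets whose successive differences $X_i$ are $i$-manifolds, and each point of $X_i$ has an open neighborhood isomorphic to $\mathbb R^i\times cL$ with $L$ a compact filtered space. *Admissible* maps are the continuous stratified maps.
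2. *Smooth.* A space is conically smooth in the sense of [AFT17, §3]. *Admissible* maps are the conically smooth maps.

Until Section 6, we index strata by their dimension. This does not affect exit paths. An *open embedding* is an isomorphism onto an open subspace.

The *core* of a basic $\mathbb R^i\times cL$ is its stratum $\mathbb R^i$. We write $\mathcal B(X)$ for the poset of open subsets of $X$ isomorphic to a basic, and $\mathcal B_i(X)$ for the subposet of those with $i$-dimensional core.

**Recollection 2.1.2.** The following properties are clear in the topological setting. For the smooth setting, see [AFT17, §3 and §7].

1. Admissible maps are closed under composition, and admissibility is a local condition. A Hausdorff space glued from countably many stratified spaces of bounded dimension along open embeddings is a stratified space.
2. Smooth maps of manifolds are admissible. For a smooth manifold $S$, the product $X\times S$ is a stratified space, and a map into it is admissible if and only if both components are.
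3. Open covers have admissible partitions of unity.
4. The radius $cL\to\mathbb R$ and the scaling action $\mathbb R_{>0}\times cL\to cL$ are admissible.

### 2.2 Families and their homotopy types

**Notation 2.2.1.** Fix a smooth function $\theta\colon\mathbb R\to[0,1]$ that is $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. A homotopy parameter $\lambda\in[0,1]$ is always turned into a real parameter by means of $\theta$.

For a presheaf of sets $F$ on smooth manifolds, let $|F|$ be the simplicial set $F(\Delta^\bullet_e)$, where $\Delta_e^n=\{t\in\mathbb R^{n+1}\mid\sum t_j=1\}$. A *concordance* from $h_0$ to $h_1$ in $F(S)$ is an element $h\in F(S\times\mathbb R)$ that agrees with $h_0$ near $S\times(-\infty,0]$ and with $h_1$ near $S\times[1,\infty)$. We suppress the parameter manifold $S$ in formulas.

**Recollection 2.2.2.** A map $F\times\mathbb R\to G$ induces a homotopy of maps $|F|\to|G|$. Furthermore:

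1. Applied to simplicial presheaves, $|-|$ inverts all maps that are weak equivalences on the stalks at $0\in\mathbb R^k$, for all $k$. Indeed, it is left adjoint to the functor sending a space $K$ to the hypersheaf $\mathrm{Map}(-,K)$; see [ADH21, Ch. 4, 5 and App. A].
2. For a sheaf $F$, the set $\pi_0|F|$ consists of the concordance classes in $F(*)$. The group $\pi_k(|F|,z)$ consists of the sections over $S^k$ that equal $z$ near the base point, modulo concordances with the same property [MW07, §2.4].
3. Suppose that a map of sheaves lifts concordances with prescribed starting point. Then $|-|$ sends its base change squares to homotopy pullbacks [MW07, Prop. A.6].

**Lemma 2.2.3.**

1. *The functor $|-|$ sends products of sheaves to homotopy products.*
2. *For maps of sheaves $A\to C\leftarrow B$, let $P$ be the sheaf of triples $(a,b,h)$, where $h$ is a concordance from the image of $a$ to the image of $b$. Then $|P|$ is the homotopy pullback of $|A|\to|C|\leftarrow|B|$.*
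3. *Let $(P_N,E_N)\to(P_{N+1},E_{N+1})$ be a sequence of pairs of simplicial sets. Suppose that each map is homotopic, as a map of pairs, to a map into $E_{N+1}$. Then $\operatorname{colim}E_N\to\operatorname{colim}P_N$ is a weak equivalence.*

*Proof.* For (1), use Recollection 2.2.2(2). The neighborhoods occurring there can be made the same in all factors. To do so, precompose with a self-map of $S^k$ that collapses a neighborhood of the base point and is pointed homotopic to the identity, and reparametrize time by $\theta$.

For (2), let $A'$ be the sheaf of pairs $(a,h)$, with $h$ a concordance starting at the image of $a$. Deform the time parameter linearly to $\theta$ and then to $0$. This shows that $|A|\simeq|A'|$.

Since $P=A'\times_CB$, it remains to see that the endpoint map $A'\to C$ lifts concordances. Let $k$ be a concordance starting at $h_1$. Choose smooth functions $m,m'\colon S\times\mathbb R\to[0,1]$ that are $0$ near times $\le0$ and $1$ near times $\geq1$, such that $h_{m}=h$ and $k_{m'}=k$. This is possible because $h$ and $k$ are stationary near these times. Let $h*k$ be the concatenation over $[0,2]$. Then $u\mapsto\big(s\mapsto(h*k)_{(1+m'(u))m(s)}\big)$ is the required lift.

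For (3), every map of pairs from $(D^k,S^{k-1})$ into the colimit factors through a finite stage. It therefore compresses into $E_{N+1}$ for some $N$. ∎

**Definition 2.2.4.** Let $\mathcal E(X,Y)$ be the sheaf sending $S$ to the set of open embeddings $X\times S\to Y\times S$ over $S$. Put $\mathrm{Emb}(X,Y)=|\mathcal E(X,Y)|$, and define $\mathrm{Iso}(X,Y)$ from the subsheaf of isomorphisms.

We denote by $\mathcal Snglr$ the ∞-category presented by the simplicial sets $\mathrm{Emb}(X,Y)$, and by $\mathcal Bsc$ its full subcategory of basics. The equivalences in $\mathcal Snglr$ are the open embeddings that are invertible up to isotopy. We set
$$\mathrm{Emb}^{\mathrm{st}}(X,Y)=\operatorname*{colim}_N\mathrm{Emb}(\sigma^NX,\sigma^NY),$$
and define $\mathrm{Iso}^{\mathrm{st}}$ in the same way.

### 2.3 Exit paths

**Recollection 2.3.1.** A stratified space $X$ is locally contractible and finite-dimensional, and hence an ANR. Equivalences of sheaves of spaces on $X$, or on a stratum of $X$, are detected on stalks [HTT, 7.2.1.12 and 7.2.3.6]. We use the following results of Lurie.

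1. The simplicial set $\mathrm{Exit}(X)$ is an ∞-category [HA, A.6.4]. For open $U,V\subset X$, the ∞-category $\mathrm{Exit}(U\cup V)$ is the pushout of $\mathrm{Exit}(U)\leftarrow\mathrm{Exit}(U\cap V)\to\mathrm{Exit}(V)$ [HA, A.7.1].
2. Sending $F$ to $U\mapsto\lim_{\mathrm{Exit}(U)}F$ is an equivalence from space-valued functors on $\mathrm{Exit}(X)$ to constructible sheaves on $X$ [HA, A.9.3].

Scaling shows that every point $x$ in the core of a basic $U$ is initial in $\mathrm{Exit}(U)$. Hence $F(U)\to F_x$ is an equivalence for every constructible sheaf $F$.

## 3 Stabilizing open embeddings

This section contains the geometric part of the argument. It makes no use of conical charts.

### 3.1 Gluing embeddings

**Proposition 3.1.1.** *For an open cover $X=U\cup V$, the following square is a homotopy pullback.*
$$\begin{array}{ccc}\mathrm{Emb}^{\mathrm{st}}(X,Y)&\to&\mathrm{Emb}^{\mathrm{st}}(U,Y)\\ \downarrow&&\downarrow\\ \mathrm{Emb}^{\mathrm{st}}(V,Y)&\to&\mathrm{Emb}^{\mathrm{st}}(U\cap V,Y)\end{array}$$

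*Proof.* Let $P_N$ be the sheaf of triples $(f,g,h)$, where $f$ and $g$ embed $\sigma^NU$ and $\sigma^NV$ into $\sigma^NY$, and $h$ is a concordance between their restrictions to $\sigma^N(U\cap V)$. It contains $E_N=\mathcal E(\sigma^NX,\sigma^NY)$ as a subsheaf. Filtered colimits commute with homotopy pullbacks. By Lemma 2.2.3, it therefore suffices to deform the stabilization map of pairs into $E_{N+1}$. After renaming, we may take $N=0$.

Consider the open subset
$$\Omega=U\times(-\infty,0)\ \cup\ (U\cap V)\times\mathbb R\ \cup\ V\times(1,\infty)\ \subset X\times\mathbb R.$$
Its fibres over $X$ are intervals. A triple $(f,g,h)$ glues to an open embedding
$$\Omega\to Y\times\mathbb R,\qquad(x,c)\mapsto(F_c(x),c).$$
Here $F_c=f$ for $c<0$, $F_c=h_c$ for $0\le c\le1$, and $F_c=g$ for $c>1$.

Choose an admissible $\varphi\colon X\to\mathbb R$ that equals $-1$ outside $V$ and $2$ outside $U$. Put $j(x,t)=\varphi(x)+\frac12\tanh t$. Then $J(x,t)=(x,j(x,t))$ is an open embedding of $X\times\mathbb R$ into $\Omega$. For $(x,c)\in\Omega$ and $\lambda\in[0,1]$, define
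$$G_{\lambda,c}(x,t)=\big(F_{(1-\lambda)j(x,t)+\lambda c}(x),\ j(x,t)\big).$$
This is a family of open embeddings, parametrized by $\lambda$ and $c$. Indeed, it is the composite of $J$ with the pullback of the family $F$ along the smooth map $(w,\lambda,c)\mapsto(1-\lambda)w+\lambda c$.

With $\mu=3\theta-1$, we obtain a homotopy of maps $P_0\to P_1$, given by
$$\big(G_{\lambda,-1},\ G_{\lambda,2},\ s\mapsto G_{\lambda,\mu(s)}\big).$$
At $\lambda=0$, the formula does not depend on $c$ and defines an open embedding of all of $X\times\mathbb R$. Hence this end of the homotopy lies in $E_1$.

At $\lambda=1$, we have $G_{1,c}=(F_c\times\mathrm{id})\circ J$. Now deform $j(x,t)$ linearly to $t$, and then deform $\mu(s)$ linearly to $s$. We arrive at the stabilization map.

If the triple lies in $E_0$, then $F_c$ does not depend on $c$, and all three homotopies stay in $E_1$. ∎

**Lemma 3.1.2.** *For a countable disjoint union $X=\bigsqcup_jX^j$, the map*
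$$\mathrm{Emb}^{\mathrm{st}}(X,Y)\to\operatorname*{colim}_N\prod_j\mathrm{Emb}(\sigma^NX^j,\sigma^NY)$$
*is a weak equivalence.*

*Proof.* The sheaf $\mathcal E(X,Y)$ is the subsheaf of $\prod_j\mathcal E(X^j,Y)$ consisting of tuples with disjoint images. Choose increasing diffeomorphisms $k_j\colon\mathbb R\to(j,j+1)$. The homotopy
$$(f_j)\mapsto\big(f_j\times((1-\lambda)\mathrm{id}+\lambda k_j)\big)$$
starts at the stabilization map, preserves disjointness, and ends in the subsheaf. The same applies at every stage $N$, so Lemma 2.2.3 gives the claim. ∎

### 3.2 From embeddings to isomorphisms

We will use the following observation repeatedly. Let $(e_a)_{a\ge a_0}$ be a family of open embeddings that is eventually stationary on each compact set, with limit $e_\infty$. Reparametrize so that $a=\infty$ is reached in finite time, and continue constantly. The resulting trace is injective and locally an open embedding. It is therefore an isotopy from $e_{a_0}$ to $e_\infty$, which we call the *completion* of the family.

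The next construction is a relative of Klee's trick.

**Lemma 3.2.1.** *Let $h$ be a concordance in $\mathcal E(X,X)$ starting at the identity. There is a family $(\Phi_a)_{a\in\mathbb R}$ of automorphisms of $X\times\mathbb R$ with the following properties.*

1. *$\Phi_0=\mathrm{id}$.*
2. *On any compact set, $\Phi_a=h_1\times\mathrm{id}$ for all $a$ beyond a bound that does not depend on $h$.*

*The construction is natural in families of such $h$.*

*Proof.* Choose a proper admissible function $p\colon X\to\mathbb R$ with $p\geq1$, and put $\chi_a(x)=\theta(a-p(x))$. Consider the maps
$$H(x,s)=(h_s(x),s),\qquad R_a(x,s)=(x,s+2a\chi_a(x)),\qquad T_a(x,s)=(x,s-a).$$
The shear $R_a$ is supported in $\{p\le a\}\times\mathbb R$. This set is proper over the $s$-axis and the parameters, so its image under $H$ is closed. Hence $HR_aH^{-1}$ extends by the identity to a family of automorphisms $R'_a$ of $X\times\mathbb R$.

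Put $\Phi_a=T_aR'_aT_a$. If $p(x)\le a-1$ and $|s|\le a-1$, the three factors act by
$$(x,s)\mapsto(x,s-a)\mapsto(h_1(x),s+a)\mapsto(h_1(x),s).\qquad∎$$

We write $\Phi(h)$ for the completion of $(\Phi_a)_{a\ge0}$, parametrized as a concordance. The following proposition refines Mazur's method of infinite repetition.

**Proposition 3.2.2.** *If $f\colon X\to Y$ is an equivalence in $\mathcal Snglr$, then $f'=f\times\mathrm{id}_{\mathbb R}$ is isotopic to an isomorphism.*

*Proof.* Let $g$ be an isotopy inverse of $f$, and put $g'=g\times\mathrm{id}$. Lemma 3.2.1 gives families of automorphisms $\alpha_a$ and $\beta_a$ that eventually agree, on compact sets, with $g'f'$ and $f'g'$ respectively. Put $e_a=\beta_a^{-1}f'\alpha_a$.

Let $K\subset X\times\mathbb R$ and $L\subset Y\times\mathbb R$ be compact. For large $a$, we have
$$e_a|_K=\beta_a^{-1}f'g'f'|_K=f'|_K,\qquad \operatorname{im}e_a\supset\beta_a^{-1}f'g'(L)=L.$$
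Run the completion of $(e_a)$ backwards from $a=\infty$. This is an isotopy, stationary on $K$, from $f'$ to an embedding whose image contains $L$. The new embedding differs from $f'$ by automorphisms of source and target, so the same statement holds for it.

Let $(L_n)$ be a compact exhaustion of $Y\times\mathbb R$. By induction, we find embeddings $f_n$ with $f_0=f'$, and compact sets $K_n\subset\operatorname{int}K_{n+1}$ exhausting $X\times\mathbb R$, such that:

- $f_n$ is isotopic to $f_{n+1}$ relative to $K_n$;
- $f_{n+1}(K_{n+1})\supset L_n$.

Concatenate these isotopies and take the completion. The limit is a surjective open embedding. ∎

**Theorem 3.2.3.** *The map $\mathrm{Iso}^{\mathrm{st}}(X,Y)\to\mathrm{Emb}^{\mathrm{st}}(X,Y)$ is a weak equivalence onto the invertible components.*

*Proof.* An invertible element becomes invertible at a finite stage. By Proposition 3.2.2, every invertible component is therefore hit. After composing with an isomorphism and renaming, it remains to show that the homotopy fibre over the identity is contractible when $X=Y$.

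By Lemma 2.2.3, this fibre is the colimit of the spaces $|\mathcal F(\sigma^NX)|$. Here $\mathcal F(X)$ is the sheaf of concordances $h$ in $\mathcal E(X,X)$ from the identity to an automorphism. We show that stabilization $\mathcal F(X)\to\mathcal F(\sigma X)$ is null-homotopic.

For $\lambda\in[0,1]$, split $h$ into
$$h'_s=h_{\lambda\theta(s)}\qquad\text{and}\qquad h''_s=h_{\lambda+(1-\lambda)\theta(s)}.$$
Concatenating $\Phi(h')$ with $h''\times\mathrm{id}$ gives a homotopy of maps $\mathcal F(X)\to\mathcal F(\sigma X)$.

At $\lambda=0$, the first part is the loop of shears $(x,s)\mapsto(x,s+2a(\chi_a(x)-1))$, which contracts linearly. Hence this end is homotopic to the stabilization map.

At $\lambda=1$, the entire concordance consists of automorphisms. Hence this end factors through the sheaf of concordances of automorphisms starting at the identity, whose realization is contractible. ∎

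**Remark 3.2.4.** Kister's theorem [Kis64] is the unstable version of Theorem 3.2.3 for $X=Y=\mathbb R^n$. The unstable version for arbitrary conically smooth spaces is posed as a problem in [AFR19, Introduction]. Theorem 3.2.3 solves that problem after stabilization.

## 4 The tangent classifier

We now relate open embeddings to exit paths. In the smooth setting, Lemma 4.1.1 and the equivalence $\mathcal Bsc_{/X}\simeq\mathrm{Exit}(X)^{\mathrm{op}}$ are due to [AFT17]. The proofs below also cover CS sets.

### 4.1 Basics and local arguments

**Lemma 4.1.1.** *An open embedding between basics with cores of the same dimension is an equivalence in $\mathcal Bsc$.*

*Proof.* For $B=\mathbb R^i\times cL$, the sets $B_\varepsilon=\{|v|<\varepsilon,\ r<\varepsilon\}$ form a neighborhood basis of the origin. Consider the isotopy
$$(v,[r,z])\mapsto\Big(\frac{v}{\sqrt{1+t^2|v|^2}},\Big[\frac r{\sqrt{1+t^2r^2}},z\Big]\Big).$$
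It preserves $B_\varepsilon$, and at $t=1/\varepsilon$ it maps $B$ isomorphically onto $B_\varepsilon$. Hence $B_\varepsilon$ is a basic and $B_\varepsilon\hookrightarrow B$ is an equivalence.

Now let $e\colon B\to B'$ be as in the statement. After a translation, it preserves origins. Choose $\delta$ and $\varepsilon$ with $e(B_\varepsilon)\subset B'_\delta\subset e(B)$. In the sequence
$$B_\varepsilon\xrightarrow{e}B'_\delta\xrightarrow{e^{-1}}B\xrightarrow{e}B',$$
both composites of two consecutive arrows are equivalences. By two-out-of-six, so is $e$. ∎

**Lemma 4.1.2.** *Let $B$ be a basic with $i$-dimensional core. Let $\mathcal U$ be a poset of open subsets of $X$ such that $\{U\in\mathcal U\mid x\in U\}$ is cofiltered for every $x\in X_i$. Then*
$$\operatorname*{colim}_{U\in\mathcal U}\mathrm{Emb}(B,U)\simeq\mathrm{Emb}(B,X).$$

*Proof.* By Lemma 4.1.1, we may replace $\mathcal E(B,-)$ by the presheaf $\operatorname{colim}_\varepsilon\mathcal E(B_\varepsilon,-)$. Its stalk at $0\in\mathbb R^k$ consists of the germs of families at the origin of $B\times\mathbb R^k$.

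A germ with target $X$ sends the origin to some $x\in X_i$. It comes from a unique germ with target $U$ precisely when $x\in U$. On stalks, the fibres of the map in question are thus nerves of cofiltered posets, and hence contractible. Apply Recollection 2.2.2(1). ∎

**Lemma 4.1.3.** *Let $\mathcal K$ be a class of open subsets of $X$ with the following properties.*

1. *$\mathcal K$ contains all disjoint unions of members of $\mathcal B(X)$, including $\emptyset$.*
2. *If $\mathcal K$ contains $U$, $V$ and $U\cap V$, then it contains $U\cup V$.*

*Then $\mathcal K$ contains every open subset of $X$.*

*Proof.* By (2), the class $\mathcal K$ contains a finite union of open sets whenever it contains these sets and all of their intersections. We show, by descending induction on $i$, that $\mathcal K$ contains every open $O$ that meets no stratum of dimension less than $i$.

Suppose first that $O$ is a disjoint union of open sets $O^j$, each of which either misses $X_i$ or lies in a chart $\mathbb R^i\times cL$. In the latter case, cover $O^j\cap\mathbb R^i$ by slightly enlarged open Whitney cubes [Ste70, Ch. VI, §1], using a lattice of cubes if the set is all of $\mathbb R^i$. These cubes are relatively compact in $O^j\cap\mathbb R^i$, and each meets a number of others that is bounded in terms of $i$. We can therefore color them with $m=m(i)$ colors so that cubes of one color are disjoint.

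Thicken each cube $D$ to a set $D\times\{r<\varepsilon_D\}\subset O^j$. Let $V_1,\dots,V_m$ be the unions of the thickened cubes of each color, taken over all $j$, and put $V_0=O\setminus X_i$. These sets cover $O$. Intersections involving $V_0$ lie in $\mathcal K$ by induction. All other intersections are disjoint unions of basics. Hence $O\in\mathcal K$.

In general, cover $O$ by $O\setminus X_i$ and the members of $\mathcal B_i(O)$. Since $O$ is finite-dimensional, this cover has an open refinement that is a finite union of disjoint families [Ost71]. The unions of these families, and all their intersections, are of the kind just treated. ∎

### 4.2 Exit paths as embedded basics

Let $W$ be the class of inclusions in $\mathcal B(X)$ between basics with cores of the same dimension. Versions of the first part of the next result are known; see [AFT17] and [DHS26].

**Proposition 4.2.1.** *There are equivalences, compatible with open inclusions:*

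1. *$\mathcal B(X)[W^{-1}]\simeq\mathrm{Exit}(X)^{\mathrm{op}}$, sending $U$ to a point of its core;*
2. *$\mathcal B(X)[W^{-1}]\simeq\mathcal Bsc_{/\sigma^kX}$ for every $k\ge0$, sending $U$ to $\sigma^kU$.*

*Proof.* (1) Restriction from sheaves on $X$ to presheaves on $\mathcal B(X)$ has a left adjoint $G\mapsto G^+$. We have $G^+_x=\operatorname{colim}_{U\ni x}G(U)$, since this holds for representables and both sides preserve colimits. Hence the counit is an equivalence.

Suppose that $G$ inverts $W$. Then $G(U)\to G^+_x$ is an equivalence for every $x$ in the core of $U$. Thus $G^+$ is constant on cores, and therefore constructible. By the last statement of Recollection 2.3.1, the unit $G(U)\to G^+(U)$ is an equivalence. The same statement shows that all constructible sheaves invert $W$.

Consequently, presheaves on $\mathcal B(X)[W^{-1}]$ are equivalent to constructible sheaves, and so to functors on $\mathrm{Exit}(X)$. Evaluation at $U$ corresponds to evaluation at a point of its core. Passing to corepresenting objects gives (1). These equivalences commute with restriction to open subsets, and hence with its left adjoint. This gives the compatibility.

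(2) Put $\mathcal D=\mathcal Bsc_{/\sigma^kX}$, and let $f\colon\mathcal B(X)\to\mathcal D$ be the functor in question. It inverts $W$ by Lemma 4.1.1.

Fix an object $d=(B\to\sigma^kX)$, with core of dimension $i+k$. Let $I$ be the ∞-category of pairs $(U,\ d\to fU)$, and let $I_i\subset I$ be the full subcategory where $U\in\mathcal B_i(X)$. The classifying space of $I_i$ is the fibre over $d$ of
$$\operatorname*{colim}_{V\in\mathcal B_i(X)}\mathrm{Emb}(B,\sigma^kV)\to\mathrm{Emb}(B,\sigma^kX).$$
By Lemma 4.1.2, it is contractible. In particular it is nonempty, so $f$ is essentially surjective by Lemma 4.1.1.

For an object $(U,\alpha)$ of $I$, the same argument with $U$ in place of $X$ shows that $I_i\times_II_{/(U,\alpha)}$ is weakly contractible. Hence $I_i^{\mathrm{op}}\to I^{\mathrm{op}}$ is cofinal [HTT, 4.1.3.1].

Now let $G$ be a presheaf on $\mathcal B(X)$ that inverts $W$. Its left Kan extension satisfies
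$$(f_!G)(d)=\operatorname*{colim}_{I^{\mathrm{op}}}G\simeq\operatorname*{colim}_{I_i^{\mathrm{op}}}G.$$
The last diagram consists of equivalences and has a weakly contractible index category. Its colimit is therefore any one of its values. Taking $d=fV$, we see that the unit $G(V)\to(f_!G)(fV)$ is an equivalence. Applied to the representable presheaves on $\mathcal B(X)[W^{-1}]$, this says that the induced functor to $\mathcal D$ is fully faithful. ∎

**Definition 4.2.2.** The *tangent classifier* of $X$ is the right fibration
$$\tau_X\colon\mathrm{Exit}(X)^{\mathrm{op}}\simeq\mathcal Bsc_{/X}\to\mathcal Bsc.$$
We identify right fibrations with presheaves. Then $\tau$ is the restricted Yoneda functor $X\mapsto\mathrm{Emb}(-,X)$.

**Corollary 4.2.3.**

1. *The functor $\tau$ sends disjoint unions to coproducts, and covers by two open sets to pushouts.*
2. *The functor $\sigma\colon\mathcal Bsc\to\mathcal Bsc$ is a right fibration, and $\sigma\circ\tau_X\simeq\tau_{\sigma X}$, naturally in $X$.*
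3. *If $x$ lies in the core of $U\in\mathcal B(X)$, then $\mathrm{Exit}(U)\simeq\mathrm{Exit}(U)_{x/}\simeq\mathrm{Exit}(X)_{x/}$.*

*Proof.* Part (1) follows from Lemma 4.1.2. By Proposition 4.2.1(2), the natural functor $\mathcal Bsc_{/X}\to\mathcal Bsc_{/\sigma X}$ is an equivalence. For basic $X$ this is the first claim of (2), and for general $X$ it is the second. In (3), all three ∞-categories are opposite to $\mathcal Bsc_{/U}$. ∎

## 5 Classification and realization

### 5.1 The stable equivalence

**Definition 5.1.1.** Let $\mathcal RFib^{\mathrm{fd}}$ be the smallest full subcategory of right fibrations over $\mathcal Bsc$ that is closed under pushouts and contains all countable coproducts of representables of bounded dimension. We call its objects *finite-dimensional*.

These are the analogues of countable, finite-dimensional CW complexes. By Lemma 4.1.3 and Corollary 4.2.3, every $\tau_X$ is finite-dimensional. Postcomposition with the right fibration $\sigma$ is left Kan extension of presheaves, so it preserves colimits and $\mathcal RFib^{\mathrm{fd}}$.

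**Theorem 5.1.2.** *The tangent classifier induces an equivalence of ∞-categories*
$$\operatorname{colim}\big(\mathcal Snglr\xrightarrow{\sigma}\mathcal Snglr\to\cdots\big)\ \xrightarrow{\ \simeq\ }\ \operatorname{colim}\big(\mathcal RFib^{\mathrm{fd}}\xrightarrow{\sigma\circ-}\mathcal RFib^{\mathrm{fd}}\to\cdots\big).$$

*Proof.* For full faithfulness, fix $X$ and $Y$. Let $\mathcal K$ be the class of open $U\subset X$ for which
$$\mathrm{Emb}^{\mathrm{st}}(U,Y)\to\operatorname*{colim}_N\mathrm{Map}(\tau_{\sigma^NU},\tau_{\sigma^NY})$$
is an equivalence.

If $U$ is a disjoint union of basics $B^j$, the Yoneda lemma identifies the target with $\operatorname{colim}_N\prod_j\mathrm{Emb}(\sigma^NB^j,\sigma^NY)$. Hence $U\in\mathcal K$ by Lemma 3.1.2. Both sides send covers by two open sets to pullbacks, by Proposition 3.1.1 and Corollary 4.2.3. Lemma 4.1.3 now gives $X\in\mathcal K$.

For essential surjectivity, consider the right fibrations that become tangent classifiers after finitely many stabilizations. They include the coproducts in Definition 5.1.1. It remains to show that they are closed under pushouts.

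By full faithfulness, any span of such objects is stably induced by open embeddings $X\leftarrow A\to Y$. We realize its pushout by an open double mapping cylinder; compare [Tan23]. Put
$$U=X\times(0,1)\cup A\times(0,2)\subset X\times\mathbb R,\qquad V=A\times(1,3)\cup Y\times(2,3)\subset Y\times\mathbb R.$$
Let $Z$ be obtained by gluing $U$ and $V$ along $A\times(1,2)$. A point of $U\setminus V$ and a point of $V\setminus U$ are separated by the projection to $\mathbb R$. Hence $Z$ is Hausdorff, and thus a stratified space.

Rescaling the last coordinate shows that $U\to X\times(0,2)$ and $V\to Y\times(1,3)$ are equivalences. The span $U\leftarrow U\cap V\to V$ is therefore equivalent to $\sigma X\leftarrow\sigma A\to\sigma Y$. By Corollary 4.2.3, $\tau_Z$ is the stabilization of the given pushout. ∎

### 5.2 Applying the equivalence

**Theorem 5.2.1.** *The map*
$$\mathrm{Iso}^{\mathrm{st}}(X,Y)\to\operatorname*{colim}_N\mathrm{Eq}_{/\mathcal Bsc}(\sigma^N\tau_X,\sigma^N\tau_Y)$$
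*is a weak equivalence. Furthermore, for each $n$ there is an $N(n)$ such that $\tau_X\simeq\tau_Y$ implies $\sigma^{N(n)}X\cong\sigma^{N(n)}Y$ whenever $X$ and $Y$ have dimension at most $n$.*

*Proof.* The first claim is the combination of Theorems 3.2.3 and 5.1.2.

Suppose that the second claim fails. Then for each $j$ there are $X^j$ and $Y^j$ of dimension at most $n$, with equivalent tangent classifiers and $\sigma^jX^j\not\cong\sigma^jY^j$.

By Theorem 5.1.2, the coproduct of these equivalences is induced, for a single $N$, by an equivalence $\bigsqcup\sigma^NX^j\to\bigsqcup\sigma^NY^j$ in $\mathcal Snglr$. This equivalence respects the summands, because the induced map of tangent classifiers does. Proposition 3.2.2 gives $\sigma^{N+1}X^j\cong\sigma^{N+1}Y^j$ for all $j$, a contradiction. ∎

The bound in Theorem A follows by applying this to $\sigma^kX$ and $\sigma^kY$. In the next two special cases, the hypotheses refer only to exit paths.

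**Corollary 5.2.2.**

1. *An open embedding is stably isotopic to an isomorphism if it induces an equivalence of exit path categories.*
2. *The space $X\times\mathbb R^N$ is isomorphic to a basic for some $N$ if and only if $\mathrm{Exit}(X)$ has an initial object.*

*Proof.* An embedding as in (1) induces an equivalence of tangent classifiers, so Theorems 5.1.2 and 3.2.3 apply. For (2), let $x$ be initial and apply (1) to a chart with $x$ in its core, using Corollary 4.2.3(3). The converse follows from Recollection 2.3.1. ∎

Recall that an ∞-category is *finite* if it is categorically equivalent to a finite simplicial set.

**Corollary 5.2.3.** *Let $\mathcal C$ be a finite ∞-category. For every right fibration $p\colon\mathcal C^{\mathrm{op}}\to\mathcal Bsc$, there are a stratified space $X$ and an equivalence $\mathrm{Exit}(X)\simeq\mathcal C$ that identifies $\tau_X$ with $\sigma^kp$ for some $k$. In particular, $\mathcal C$ is an exit path category if and only if such a $p$ exists.*

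*Proof.* The presheaf corresponding to $p$ is a colimit of representables indexed by $\mathcal C^{\mathrm{op}}$. This is a finite colimit, so $p$ lies in $\mathcal RFib^{\mathrm{fd}}$. Apply Theorem 5.1.2. For the converse, take $p=\tau_X$. ∎

Explicitly, $p$ is a functorial choice of basics $p(c)$ such that the induced functors $\mathcal C_{c/}\to\mathrm{Exit}(p(c))$ are equivalences. The following examples show that these data cannot be omitted.

**Example 5.2.4.** Let $X$ and $Y$ be the quotients of $\mathbb C^2$ by $\mathbb Z/7$, acting with weights $(1,1)$ and $(1,2)$. They are cones on homotopy equivalent lens spaces. Hence $\mathrm{Exit}(X)\simeq\mathrm{Exit}(Y)$, and all strata are parallelizable.

A stratified homeomorphism $X\times\mathbb R^N\cong Y\times\mathbb R^N$ would lift to the branched covers. It would thus give a topological equivalence of the two stabilized representations, up to an automorphism of $\mathbb Z/7$. In odd order, this forces a linear equivalence [HP82], and there is none.

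**Example 5.2.5.** The following finite layered ∞-categories are not exit path categories of conically smooth spaces. Hence Conjecture 1.0.2 is false.

1. *The poset $[2]$.* By Corollary 4.2.3(3), the link $L$ of the lowest stratum would satisfy $\mathrm{Exit}(L)\simeq[1]$. The lower stratum of $L$, and the link of that stratum, would be closed contractible manifolds, and hence points. Then $L$ would be a compact $1$-manifold with exactly one boundary point.
2. *The ∞-category with objects $0$ and $1$, contractible endomorphism spaces, $\mathrm{Map}(0,1)=\mathbb RP^2$ and $\mathrm{Map}(1,0)=\emptyset$.* The link would be a closed manifold homotopy equivalent to $\mathbb RP^2$, and hence non-orientable. But its product with a Euclidean space would be open in the contractible upper stratum.

In the second example, both undercategories are exit path categories of basics. The obstruction lies in making the choice of basics functorial.

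## 6 Conically smooth approximation

We now work in the smooth setting and allow arbitrary stratifying posets.

**Notation 6.0.1.** Let $X$ and $Y$ be stratified over $P$ and $Q$, and fix a map of posets $P\to Q$. Open subsets of $X$ and $Y$ are regarded as spaces over $Q$.

Let $M^{\mathrm{sm}}(X,Y)$ be the realization of the sheaf sending $S$ to the conically smooth maps $X\times S\to Y$ over $Q$. Define $M^{\mathrm{top}}(X,Y)$ in the same way, using continuous maps. Let $M^{\mathrm{cat}}(X,Y)$ be the Kan complex of functors $\mathrm{Exit}(X)\to\mathrm{Exit}(Y)$ over $Q$.

The mapping spaces in Conjecture 1.0.1 are the disjoint unions of $M^{\mathrm{sm}}$ and of $M^{\mathrm{top}}$ over all maps $P\to Q$. Suppose that $P$ is the poset of components of strata, ordered by the frontier relation. Then every functor $\mathrm{Exit}(X)\to Q$ factors uniquely through $P$, so the disjoint union of the $M^{\mathrm{cat}}$ is the space of all functors. Hence Theorem C follows from the next result.

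**Theorem 6.0.2.** *The natural maps $M^{\mathrm{sm}}(X,Y)\to M^{\mathrm{top}}(X,Y)\to M^{\mathrm{cat}}(X,Y)$ are weak equivalences.*

*Proof.* Let $M$ denote any of the three functors. Each is invariant under multiplying either argument by $\mathbb R$. We argue by induction on $\dim X$, for all $Y$ at once, starting from $X=\emptyset$.

*Step 1: reduction of the source.* By Lemma 2.2.3(1), or trivially in the case of $M^{\mathrm{cat}}$, the functor $M(-,Y)$ sends disjoint unions to products.

It also sends covers by two open sets to pullbacks. For $M^{\mathrm{cat}}$, this is Recollection 2.3.1(1). For the other two functors, repeat the proof of Proposition 3.1.1 with the homotopy
$$G_{\lambda,c}(x)=F_{(1-\lambda)\varphi(x)+\lambda c}(x),$$
which needs no stabilization.

By Lemma 4.1.3, we may assume that $X$ is a basic, and then that $X=cZ$. Let $q\in Q$ be the image of the cone point.

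*Step 2: reduction of the target.* Let $\mathcal U$ be the poset of basic open subsets of $Y$ whose core lies in $Y_q$. For $U\in\mathcal U$, the core is all of $U_q$. We claim that
$$\operatorname*{colim}_{U\in\mathcal U}M(cZ,U)\simeq M(cZ,Y).$$
For $M^{\mathrm{sm}}$ and $M^{\mathrm{top}}$, the proof of Lemma 4.1.2 applies with germs of maps in place of germs of embeddings. Taking $Z=\emptyset$, we obtain in particular that $\operatorname{colim}U_q\simeq Y_q$.

For $M^{\mathrm{cat}}$, evaluate at the cone point, which is initial in $\mathrm{Exit}(cZ)$. The fibre of $M^{\mathrm{cat}}(cZ,Y)\to Y_q$ over $y$ is the space of functors $\mathrm{Exit}(cZ)\to\mathrm{Exit}(Y)_{y/}$ over $Q$ that preserve initial objects. By Corollary 4.2.3(3), we therefore have
$$M^{\mathrm{cat}}(cZ,U)\simeq U_q\times_{Y_q}M^{\mathrm{cat}}(cZ,Y).$$
The claim follows because colimits of spaces are stable under base change. We may thus assume that $Y=\mathbb R^j\times cW$, with $Y_q=\mathbb R^j$.

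*Step 3: maps between cones.* Let $O\subset cZ$ be the set of points not lying over $q$. Then $O=\mathbb R_{>0}\times O'$, where $O'\subset Z$ is open and has dimension less than $\dim cZ$. By induction, the theorem holds for $M(O,Y\setminus Y_q)$. The factor $\mathbb R^j$ plays no role. It therefore suffices to show that
$$\pi\colon M(cZ,cW)\to M(O,W),$$
given by restriction and projection, is an equivalence in all three cases.

Consider $M^{\mathrm{cat}}$ first. There are no exit paths from $O$ to its complement, and the cone point of $cW$ is initial. Hence the functors over $Q$ are exactly the left Kan extensions of functors over $Q$ on $\mathrm{Exit}(O)$. Now apply [HTT, 4.3.2.15].

In the other two cases, a map has the form $[\rho,g]$. Here $g\colon O\to W$ is its image under $\pi$, and $\rho\geq0$ is a function that is positive exactly on $O$. Choose $\delta$ as in Lemma A.0.2(1). Then $g\mapsto[\delta^2,g]$ is a section of $\pi$, and
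$$[(1-\lambda)\rho+\lambda\delta^2,\ g]$$
deforms the identity into that section. These formulas preserve continuity because $W$ is compact. They preserve conical smoothness, also in families, by Lemma A.0.2(2) and (3). ∎

**Remark 6.0.3.** Theorem 6.0.2 extends to spaces of unbounded dimension. Using a proper function, write $X=U\cup V$, where $U$, $V$ and $U\cap V$ are disjoint unions of relatively compact open sets. These sets are finite-dimensional, and Step 1 applies. The dimension of $Y$ enters only through Corollary 4.2.3(3), which passes to increasing unions.

## A A flat extension lemma

This is the only place where we use the definition of conical smoothness, rather than its formal properties.

**Recollection A.0.1** ([AFT17, Def. 3.1.4 and §3.3]). Let $f\colon\mathbb R^i\times cZ\to cW$ be a continuous map sending the core to the cone point. It is *$C^1$ along the core* if the rescaled map
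$$(t,v,p,[r,z])\mapsto t^{-1}\cdot f(p+tv,[tr,z]),\qquad t>0,$$
extends continuously to $t=0$. The value at $t=0$ is a continuous map $Df\colon\mathbb R^{2i}\times cZ\to cW$, which need not be stratified. The map $f$ is $C^n$ along the core if, in addition, $Df$ is $C^{n-1}$ along the core.

A stratified map $f\colon X\to cW$ is conically smooth if two conditions hold:

- it is conically smooth on the preimage $O$ of the complement of the cone point;
- it is $C^\infty$ along the core of every chart whose core misses $O$.

Real-valued functions are treated in the same way, using difference quotients along all cores. In particular, a conically smooth function $u$ that vanishes on a core satisfies $|u(p+tv,[tr,z])|\le Ct$, locally uniformly.

**Lemma A.0.2.** *Let $X$ be conically smooth, and let $O\subset X$ be an open union of strata.*

1. *There is a conically smooth function $\delta\colon X\to\mathbb R$ that is positive on $O$ and zero elsewhere.*
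2. *Let $\delta$ be such a function, and let $g\colon O\to W$ be conically smooth with $W$ compact. Then $[\delta^2,g]$, extended by the cone point, is a conically smooth map $X\to cW$.*
3. *Suppose in addition that $f=[\rho,g]\colon X\to cW$ is conically smooth, and let $a$ be a conically smooth function with values in $[0,1]$. Then $[a\rho+(1-a)\delta^2,\ g]$ is conically smooth.*

*Proof.* (1) We use induction on the dimension. By a partition of unity, it suffices to treat a chart $\mathbb R^i\times cZ$. If its core lies in $O$, take $\delta=1$.

Otherwise $O=\mathbb R^i\times\mathbb R_{>0}\times O'$. Take $\delta=r^2\delta'$, where $\delta'$ is a function as in (1) for $O'\subset Z$. This is conically smooth away from the core. In any chart centered on the core, it is bounded by $Ct^2$ under rescaling, because $r$ is conically smooth and $\delta'$ is bounded. Its derivative along the core therefore exists and is zero. Hence it is $C^\infty$ along the core.

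(2) The map is conically smooth on $O$. Along a core outside $O$, the radius of the rescaled map is bounded by $Ct$. Thus the derivative exists and is constant at the cone point, and so it is $C^\infty$ along the core.

(3) On $O$, the radius is positive and conically smooth, so the map is conically smooth there. Along a core outside $O$, the rescaled map has the same $W$-coordinate as the rescaling of $a\cdot f$, and the two radii differ by at most $Ct$. Its derivative therefore exists and equals $a(p)\cdot Df$, where $a(p)$ denotes the restriction of $a$ to the core.

If $F$ is $C^1$ along the core, then so is $a(p)\cdot F$, with derivative $a(p)\cdot DF$. By induction, $a(p)\cdot Df$ is $C^\infty$ along the core. ∎
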